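# Smoothing Without Opening the Black Box: The Optimal Exponent for Separable Nonsmooth Composite Convex Minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smoothing and primal-dual methods minimize $f(x)+g(Ax)$ to accuracy $\varepsilon$ in $O(1/\varepsilon)$ iterations, but they need the matrix $A$ and proximal maps. Methods that see only values and subgradients of the objective need order $1/\varepsilon^2$ calls in general. We show that the extra access is unnecessary when $f$ and $g$ are separable and Lipschitz, and more generally for every Lipschitz sum of convex ridge functions. For each $\gamma>0$, a randomized method solves all such problems with $O(\varepsilon^{-1-\gamma})$ calls to the ordinary first-order oracle, independently of the dimension and the number of terms. The exponent $1$ is optimal. The class includes least absolute deviations, the hinge loss, total variation models and the square-root LASSO.

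## 1. Introduction

We consider the nonsmooth composite convex problem
$$P^\star:=\min_{x\in\mathbb R^n}\{P(x):=f(x)+g(Ax)\}.\tag{1}$$
Let $P$ be $L_P$-Lipschitz, with a minimizer within distance $R$ of the starting point. If a method sees only values and subgradients of $P$, it needs order $(L_PR/\varepsilon)^2$ calls in the worst case [13]. If it can multiply by $A$ and $A^\top$ and evaluate proximal maps, the dependence on $\varepsilon$ drops to $1/\varepsilon$ [4, 14]. Tran-Dinh, Fercoq and Cevher [18] attain this rate for the last iterate, without fixing $\varepsilon$ in advance, by combining smoothing, acceleration and homotopy.

The usual explanation of this gain is that one must look inside the black box [8]. However, the lower bound of [13] uses a maximum of linear functions, whereas many applications of (1) use sums of one-dimensional losses or of Euclidean norms. This leads to our question: *for these problems, does the faster rate require access to the structure, or only its existence?*

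We show that existence is enough.

### 1.1. Our approach

*Smoothing.* Averaging $P$ along a line smooths each of its terms. An accurate gradient of the average is expensive, so we compute it rarely. In between we use a majorant built from few samples. This majorant is again a nonsmooth sum of ridge functions, but it matters only at a smaller scale of function values. We treat it recursively.

*Pushing.* The recursion gains only if the majorant has small gradients where it has small values. This fails when many kinks lie near a sample point. When a direction exposes such kinks, we push the sample points along it with a random sign. A martingale argument bounds the number of pushes.

*Acceleration.* The outer loop couples descent on the current model with online gradient descent. It needs the linearizations of the model to be valid lower bounds only on average.

### 1.2. Our contributions

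- **(a)** (*Algorithm and convergence theory*) For every $\gamma>0$, we solve every problem in the class with $O((L_PR/\varepsilon)^{1+\gamma})$ first-order calls (Theorem 3.4). The method knows only $L_P$, $R$ and $\varepsilon$.
- **(b)** (*Optimality*) Order $L_PR/\varepsilon$ calls are necessary (Theorem 4.2).
- **(c)** (*Special case*) With a regularizer $\frac\lambda2\|x\|^2$, as in support vector machines, $O((L_P^2/(\lambda\varepsilon))^{1/2+\gamma})$ calls suffice (Corollary 4.1).

These are complexity results. The constants grow rapidly as $\gamma\to0$, and we do not propose the method as a practical solver.

### 1.3. Paper organization

Section 2 introduces the problem class and the smoothed functions. Section 3 presents the algorithm and its convergence theory. Section 4 treats regularized problems and the lower bound, and Section 5 discusses earlier work. The lemmas are proved in the appendix.

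## 2. Ridge sums and smoothed functions

### 2.1. Basic assumption

A *ridge sum* is a function
$$h(x)=\ell(x)+\sum_k|u_k(x)|,\qquad u_k(x)=a_k^\top x-\beta_k,\quad a_k\ne0,$$
with $\ell$ affine. We call the $u_k$ its *kinks*. The sum may be an integral against a $\sigma$-finite measure with $\int\|a_k\|<\infty$. If $\int|\beta_k|$ diverges, we subtract $|\beta_k|$ under the integral; only differences are used below.

A Lipschitz convex function of one variable is a ridge sum, with half its second derivative as the measure. So is a Euclidean norm, since $\|v\|=\sqrt{\pi/2}\,\mathbb E|Z^\top v|$ for a standard Gaussian $Z$. Hence (1) is a ridge sum whenever $f$ and $g$ are finite sums of Lipschitz convex functions of single coordinates and of Euclidean norms of blocks.

**Assumption A.1.** $P$ is an $L_P$-Lipschitz ridge sum with a minimizer $x^\star$ such that $\|x^\star-x^0\|\le R$. At a query $x$, the oracle returns $P(x)$ and an arbitrary subgradient.

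We rescale so that $L_P=1$, $x^0=0$ and $R=1/2$. We then translate $P$ by a uniformly random vector of norm at most $1/2$, so that $\|x^\star\|\le1$. Almost surely, the kinks that vanish at any given rational point form a null set. All queries will be rational, so we may assume that no kink vanishes at a query and that $P$ is differentiable there.

The growth of $P(s\xi)+P(-s\xi)$ as $s\to\infty$ gives $\sum_k|a_k^\top\xi|\le\|\xi\|$. Every ridge sum built below satisfies
$$\sum_k|a_k^\top\xi|\le2\|\xi\|.\tag{2}$$

### 2.2. Basic notation

For a ridge sum $h$ and $M\ge1$, define
$$Q_h(x;\xi):=\tfrac12[h(x+\xi)+h(x-\xi)]-h(x)=\sum_k\big(|a_k^\top\xi|-|u_k(x)|\big)_+,$$
$$D_h^M(x,y):=\frac{h(y+M(x-y))-h(y)}M-\langle\nabla h(y),x-y\rangle=2\sum_k\Big(-\operatorname{sgn}(u_k(y))\,a_k^\top(x-y)-\frac{|u_k(y)|}M\Big)_+.$$
The magnified Bregman distance $D_h^M$ is nondecreasing in $M$. As a function of $x$, it is a nonnegative ridge sum with kinks $u_k(x)-(1-1/M)u_k(y)$.

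Fix an integer $m\ge50$. For a power of two $b$, set
$$K=b^{2m},\qquad r=2m^2,\qquad N=b^r,\qquad T=N^m,\qquad \bar M=K\sqrt N.$$
We take the smallest $b$ that exceeds a large constant $b_0(m)$ and satisfies $T^{1-22/m}\ge1/\varepsilon$. The letter $C$ denotes constants depending only on $m$.

All query norms and operation counts below are at most $T^C$, and all scale parameters lie in $[T^{-C},T^C]$. We then choose a power of two $\Lambda=\Theta(\log T)$ so large that $e^{-\Lambda}$ remains negligible when multiplied by such quantities. We write "negl" for errors of this size and absorb them in the slack of our inequalities. Every fixed power of $\Lambda$ is $o(b)$.

### 2.3. Smoothed functions and their properties

Let $h\ge0$ be a ridge sum. Fix an *origin* $o$, a number $0<\eta\le1/b$, a *width vector* $\chi$, and at most $r$ *shifts* $\zeta_j$. Put
$$p=o+\chi/\eta,\qquad v_k=\eta u_k(p),\qquad w_k=|v_k|.$$
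Let $\zeta=\sum_j\pm\zeta_j$ with independent fair signs, and let $t$ be an independent symmetric variable in $[-\Lambda,\Lambda]$. Then
$$\mathbb E\Big[(1+\eta t)\,h\Big(\frac{x+\zeta+\eta tp}{1+\eta t}\Big)\Big]=\ell(x)+\sum_k\mathbb E\,|u_k(x+\zeta)+tv_k|.\tag{3}$$
We use three laws for $t$, which give three ridge sums:

- $F$: the Laplace law with density $\frac12e^{-|t|}$, clipped to $[-\Lambda,\Lambda]$;
- $\hat F$: its unbiased random rounding to the fine grid $\bar M^{-1}\mathbb Z$;
- $G$: its unbiased random rounding to the coarse grid $b^{-2}\mathbb Z$.

The functions $\hat F$ and $G$ are finite sums, computable from the oracle for $h$. We use $F$ only in the analysis. With $\alpha(u):=e^{-|u|}\mathbf 1\{|u|\le\Lambda+1\}$, define
$$B(x):=\mathbb E\sum_kw_k\,\alpha\Big(\frac{u_k(x+\zeta)}{w_k}\Big),\qquad q(\xi):=\sum_k\big(|a_k^\top\xi|-w_k\big)_+=\eta\,Q_h(p;\xi/\eta).$$
The last expression shows that $q$ is computable.

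**Lemma 2.1.**

(a) We have $h\le F\le\hat F\le G\le2F$. Deleting a shift does not increase $F$, $\hat F$ or $G$.

(b) We have $B(x)\le F(x)+\mathrm{negl}$ and $B(x)\le4(\|\chi\|+\eta\|x-o\|+\sum_j\|\zeta_j\|)$.

(c) Suppose that $\rho\delta\ge T^{-C}$ and $q(2^l\xi)\le4^l\rho\|\xi\|^2+\delta$ for all integers $l\ge0$. Then $Q_F(x;\xi)\le C\Lambda(\rho\|\xi\|^2+\delta)$ for every $x$. Replacing $\chi$ by $\chi\pm\xi$ with a fair sign raises $F(x)$ in expectation by at most $C\Lambda^3(\rho\|\xi\|^2+\delta)$.

The next lemma shows that the coarse function supplies a majorant for $F$. Put
$$\mathcal M(x,y):=D^1_G(x,y)+\sum_{M=1,2,4,\dots,\bar M}\lambda_MD^M_G(x,y),\qquad\lambda_M:=\min\{1/b,\ b/M\}.$$

**Lemma 2.2.** For all rational $x$ and $y$,
$$F(x)\le F(y)+\langle\nabla\hat F(y),x-y\rangle+\Big(1-\frac1{4b}\Big)\mathcal M(x,y)+\frac{C\,B(y)}{\bar M^2}.$$

## 3. The black-box smoothing algorithm

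The algorithm runs in phases. A phase starts from a point whose objective residual is at most $\Delta\ge\varepsilon$ and aims to halve this bound.

### 3.1. The method

A phase maintains a current position $x$ and a tree of *nodes*. A node has a ridge sum $h\ge0$, an origin $o$, a scale $\nu$, a stiffness $L$, and a width vector $\chi$ that starts at $0$.

The root has $h=P-P^\star$, the starting point as origin, $\nu=b\Delta$, $L=b^{30}/\nu$ and $\eta=T^{-4}$. The constant $P^\star$ cancels from everything the algorithm computes. All other nodes have $\eta=1/b$, $h(o)=0$ and $\nabla h(o)=0$.

**Levels and children.** A node is a *leaf* if $\nu\le\Delta/(bT)$. Every other node has levels $i=1,\dots,r$, with
$$\delta_i=\nu b^{-i},\qquad L_i=\Lambda^{3i}Kb^{11}L,\qquad s_i=b^2\sqrt{\delta_i/L_i}.$$
We also use the first two formulas for $i=0$. Level $i$ stores a shift $\zeta_i$, an *anchor* $x_i$, an earlier value $\chi_i$ of $\chi$, and *odds* $\omega_i$.

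Let $G_i$ be the coarse function (3) with width vector $\chi_i$ and shifts $\zeta_1,\dots,\zeta_i$. Without a subscript, $F$, $\hat F$ and $G$ use the current $\chi$ and all shifts. We will always have $\chi_r=\chi$, so that $G_r=G$.

Level $i$ holds one child, with origin $x_i$ and scale $\nu_i=\delta_i/(Kb)$. Its function $h_i$ and its stiffness are
$$h_i=K^{-1}D^{2b^3}_{G_i}(\cdot,x_i)\ \text{ and }\ b^{40}L\quad(i<r),\qquad\qquad h_r=\mathcal M(\cdot,x_r)\ \text{ and }\ K^3L.$$
In both cases,
$$h_i\ge K^{-1}D_{G_i}^{2b^3}(\cdot,x_i).\tag{4}$$
The tree has depth at most $m^2+1$, so it has at most $C$ nodes at any time. In each $h_i$, the coefficients of the functions $D^M_{G_i}$ sum to at most $1+C\Lambda/b$, which gives (2).

**The model.** Each node has a convex *model* $U$. For a leaf, $U=G$. For any other node,
$$U=\langle\nabla\hat F(x_r),\cdot\rangle+\sum_{i=1}^rU_i,$$
where $U_i$ is the model of the child of level $i$.

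**Conditions.** A non-root node *overflows* if $G(x)+L\|\chi\|^2>\nu$. A vector $\xi$ *violates* level $i$ if
$$Q_{G_i}(x_i;\xi)>L_i\|\xi\|^2+\delta_i.$$
Each node also has a threshold $\nu'=b^{-22}\nu$ and a potential
$$\Pi(\chi):=\eta\,h(o+\chi/\eta)-\tfrac L2\|\chi\|^2,$$
which satisfies
$$\tfrac12[\Pi(\chi+\xi)+\Pi(\chi-\xi)]-\Pi(\chi)=q(\xi)-\tfrac L2\|\xi\|^2.\tag{5}$$
A node may *report* a vector at which $\Pi>\nu'$. Its parent converts this into a vector violating the level that holds the node (Lemma A.2), and calls Push on that level. At the root, $\Pi\le\eta\Delta+1/(2L)\le\nu'$ everywhere, so the root skips these checks and never reports.

**Operations.** None of the following changes $x$. A new node that is not a leaf calls Reset$(1)$.

- **Anchor$(i,\omega)$.** Set $x_i=x$ and $\omega_i=\omega$. Replace the child of level $i$ by a new one. If $i<r$, call Reset$(i+1)$.
- **Reset$(i)$.** Set $\zeta_i=0$ and $\chi_i=\chi$. Start a new *run* of level $i$ with an empty list of vectors. Call Anchor$(i,e^{-\Lambda})$.
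- **Refresh$(i)$.** Set $\chi_i=\chi$ and call Anchor$(i,2\omega_i)$.
- **Test$(\xi,s)$.** Among the vectors $2^l\xi$, $l\ge0$, of norm at least $s$, let $\xi'$ maximize $q(\xi')/\|\xi'\|^2$. The test *passes* if $\xi=0$ or this ratio is at most $L$. Otherwise it *fails*, and one of two things happens.
  - If $\Pi(\chi+\xi')$ or $\Pi(\chi-\xi')$ exceeds $\nu'$, report that vector.
  - If not, replace $\chi$ by $\chi\pm\xi'$ with a fair sign. Then call Reset$(j)$ for the smallest $j$ with $b^8L_j\|\chi-\chi_j\|^2>\delta_j$.

The last operation, **Push$(i,\xi)$**, is called only when $\xi$ violates level $i$. Let $\xi_1,\dots,\xi_J$ be the list of the current run followed by $\xi$, and let $\chi^{\rm s}$ be the value of $\chi$ when the run started. Let $\Xi$ range over the sums $\sum_j\pm\xi_j$ given by a 4-wise independent family of signs of size $J^{O(1)}$. The *probes* are the vectors $2^l\Xi$, $l\ge0$, of norm at least $\delta_{i-1}/2$.

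1. If $i\ge2$ and level $i-1$ is violated by a probe or by $b^4(\chi^{\rm s}-\chi_{i-1})$, call Push on level $i-1$ with that vector and stop. If $i=1$ and $\Pi(\chi^{\rm s}\pm\text{probe})>\nu'$ for some probe and sign, report that vector and stop.
2. Otherwise the push is *accepted*. Append $\xi$ to the list and draw $\zeta'=\zeta_i\pm\xi$ with a fair sign. The *load* of the run is $\sum_j(1+L_i\|\xi_j\|^2/\delta_i)$. If it exceeds $b^2$, call Reset$(i)$ and stop.
3. Call Test$(\zeta',s_i)$. If it fails, stop.
4. Set $\zeta_i=\zeta'$ and call Anchor$(i,e^{-\Lambda})$.

These operations preserve
$$\|\zeta_i\|\le s_i,\qquad b^8L_i\|\chi-\chi_i\|^2\le\delta_i.\tag{6}$$
A move of $\chi$ in step 3 has length at least $s_i$, so it resets level $i$. Thus $\chi_r=\chi$, and every Push replaces or destroys the child of its level.

The tree is *settled* if no node overflows and no level $i$ is violated by its drift $b^4(\chi-\chi_i)$. To *settle* the tree, repeat the following until it is settled. If some node overflows, take one closest to the root and reset the level that holds it. Otherwise, call Push with a violating drift.

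### 3.2. The algorithmic template

Let $L^*$ be $b$ times the largest stiffness in the tree. Let $\tau$ be a power of two within a factor $2$ of $(L^*\Delta)^{-1/2}$. Here $U$ denotes the model of the root.

**Algorithm 1** (one phase). Create the root at the starting point $x$ and set $z=0$. Repeat the following until $T$ cuts have been issued or $TN^2$ nodes have been created.

1. Settle the tree.
2. Move $x$ to a point $y\in[x,z]$ with $\langle\nabla U(y),z-y\rangle\ge0$ and $U(y)\le U(x)+\mathrm{negl}$. If the tree is no longer settled, go to 1.
3. Let $\mathbf g=\nabla U(x)$, rounded to a rational vector with negligible error. Each leaf calls Test$(\mathbf g/L^*,\sqrt{\nu/(bL)})$. At the first failure, go to 1.
4. Choose an action at random. The action "cut" has weight $1$, and each level in the tree with odds $\omega<T$ has weight $1/\omega$.
   - If a level is chosen, refresh it.
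   - If "cut" is chosen, issue a cut: record $y_t=x$ and $\mathbf g_t=\mathbf g$, then set $z:=z-\tau\mathbf g$ and $x:=x-\mathbf g/L^*$.

Return the best of the starting point and the recorded points.

Step 2 uses bisection on the directional derivative, and returns an endpoint if there is no sign change. A failed test at a leaf always ends in a report, because (5) gives the average $\nu/(2b)>\nu'$ or more. So leaves keep $\chi=0$.

**Per-iteration complexity.** Evaluating a child's function takes at most $b^3$ evaluations of its parent's function. Hence any node's function costs at most $T^{2/m}$ oracle calls.

By (2), only $O(\Lambda)$ dyadic multiples of a vector can fail any of the checks. The gradient $\nabla\hat F$ takes $C\Lambda\bar M$ evaluations. So each operation and each step above costs at most $CN$ evaluations.

Every pass through the loop, and every pass through the settling loop, issues a cut or creates a node. A phase therefore uses at most $CT^{1+5/m}$ oracle calls. Since $\|\mathbf g\|\le C$, the points $x$ and $z$ have norm at most $T^2$ throughout.

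### 3.3. Convergence analysis

Define the *energy* of a node as $\mathcal E:=F(x)+L\|\chi\|^2$. By Lemma 2.1(a), an overflowing node has $\mathcal E>\nu/2$, and any other node has $h(x)\le\mathcal E\le\nu$.

In the analysis, we also stop the phase if the root satisfies the overflow inequality at a moment when overflows are checked. All sums below run up to the stopping time.

The *work* $W$ of a node is the total change of its model caused by moves of $x$ during its life. Changes caused by operations are not counted. Let $\nu_{\min}$ be the smallest scale in the tree, and put $\mu=b^{-5}\nu_{\min}/2$.

**Lemma 3.1** (work). Let $\mathcal N$ count a node and all descendants created during its life. Conditionally on the history at its creation,
$$\mathbb E[W+\mathcal E^{\rm start}-\mathcal E^{\rm end}]+b^{-5}\nu\ge\mu\,\mathbb E\,\mathcal N.$$

The gradient of the root's model has the form $\nabla U(y_t)=\nabla\ell+\sum_k\hat\sigma_ka_k$, with multipliers $\hat\sigma_k$ given in Appendix A.6. The associated *cut* is the affine function $\hat\ell_t=\ell+\sum_k\hat\sigma_ku_k$, where $P-P^\star=\ell+\sum_k|u_k|$. The multipliers may leave $[-1,1]$, so a single cut need not be a lower bound.

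**Lemma 3.2** (validity on average). $\mathbb E\sum_t\hat\ell_t(x^\star)\le\mathrm{negl}$.

**Lemma 3.3** (tightness). $\mathbb E\sum_t[P(y_t)-P^\star-\hat\ell_t(y_t)]\le T\Delta/b+\mathrm{negl}$.

**Theorem 3.4.** For every $\gamma>0$ there are a constant $C_\gamma$ and a randomized method with the following property. Under Assumption A.1, for $0<\varepsilon\le L_PR$, the method makes at most
$$C_\gamma\,(L_PR/\varepsilon)^{1+\gamma}$$
oracle calls and returns, with probability at least $9/10$, a point $x$ with $P(x)-P^\star\le\varepsilon$.

*Proof.* Consider a phase whose starting residual is at most $\Delta$.

At a cut, put $\xi=\mathbf g_t/L^*$. No leaf overflows and every leaf has passed its test. By Lemma 2.1(a,c), each leaf satisfies
$$Q_G(y_t;\xi)\le2F(y_t)+2Q_F(y_t;\xi)\le C\nu+C\Lambda L\|\xi\|^2.$$
The model $U$ is a linear function plus the models of the leaves. Hence $Q_U(y_t;\xi)\le C\Delta/(bT)+L^*\|\xi\|^2/4$. By convexity,
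$$U(y_t-\xi)\le U(y_t)-\langle\nabla U(y_t),\xi\rangle+2Q_U(y_t;\xi)\le U(y_t)-\frac{\|\mathbf g_t\|^2}{2L^*}+\frac{C\Delta}{bT}.$$
The line searches add negligible work, so the root has $W\le\Delta-\sum_t\|\mathbf g_t\|^2/(2L^*)$. Since $\mathcal E^{\rm start}\le\Delta$, Lemma 3.1 gives
$$\mathbb E\,\mathcal E^{\rm end}+\frac1{2L^*}\,\mathbb E\sum_t\|\mathbf g_t\|^2+\mu\,\mathbb E\,\mathcal N\le3\Delta.\tag{7}$$

We have $\nu_{\min}\ge\Delta/(b^2TNK)$. By (7) and Markov's inequality, the root overflows with probability at most $6/b$, and $\mathcal N$ reaches $TN^2$ with probability at most $1/b$. Otherwise all $T$ cuts are issued.

From a parent to a child, the stiffness grows by at most the $(20/m)$-th power of the ratio of their scales. The ratio of the root's scale to $\nu_{\min}$ is at most $T^2$. Therefore $L^*\Delta\le b^{30}T^{40/m}$.

Step 2 gives $\langle\mathbf g_t,y_t-z_t\rangle\le\mathrm{negl}$, where $z_t$ is the value of $z$ at cut $t$. Lemmas 3.2 and 3.3, the regret bound for gradient descent, and (7) now yield
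$$\mathbb E\sum_t[P(y_t)-P^\star]\le\frac{T\Delta}b+\frac1{2\tau}+\frac\tau2\,\mathbb E\sum_t\|\mathbf g_t\|^2+\mathrm{negl}\le\frac{T\Delta}b+C\sqrt{L^*\Delta}\le\frac{2T\Delta}b.$$
The last step uses $C\sqrt{L^*\Delta}\le T^{21/m}\le T\varepsilon/b$. So the phase returns a point with residual at most $\Delta/2$, except with probability $11/b$.

Run the phases $\Delta=1,\frac12,\frac14,\dots$ while $\Delta\ge\varepsilon$. There are $O(\log T)$ of them, so they all succeed with probability at least $9/10$. They use $CT^{1+6/m}\le C\varepsilon^{-(m+6)/(m-22)}$ calls in total. Taking $m$ large proves the theorem. ∎

## 4. A special instance and a lower bound

### 4.1. The regularized case

**Corollary 4.1.** Let $P$ be an $L_P$-Lipschitz ridge sum, let $\lambda>0$, and put $\kappa=L_P^2/(\lambda\varepsilon)\ge2$. For every $\gamma>0$, an $\varepsilon$-minimizer of $P+\frac\lambda2\|\cdot\|^2$ can be found with probability $9/10$ using $O(\kappa^{1/2+\gamma})$ calls to the oracle for $P$.

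*Proof.* Put $\rho=L_P/\lambda$ and $a=c\rho\log\kappa$, with $c$ a large constant. Let $\varphi(s)=s^2/2$ for $|s|\le a$, continued linearly. The function $\phi(x)=\lambda\,\mathbb E\varphi(Z^\top x)$, with $Z$ standard Gaussian, is an explicit $\lambda a$-Lipschitz ridge sum. It lies below $\frac\lambda2\|x\|^2$. On the ball $\|x\|\le8\rho$, it is $\lambda/2$-strongly convex and within $\varepsilon/2$ of $\frac\lambda2\|x\|^2$.

Every point at which $P+\phi$ is at most its value at $0$ therefore lies in this ball. If such a point has residual at most $\Delta$, it is within $2\sqrt{\Delta/\lambda}$ of the minimizer. Theorem 3.4 halves the residual with $O((\sqrt\kappa\log\kappa)^{1+\gamma})$ calls whenever $\Delta\ge\varepsilon/2$. We start at $0$, repeat each halving $O(\log\kappa)$ times, and keep the best point. After $O(\log\kappa)$ halvings the residual of $P+\phi$ is at most $\varepsilon/2$. ∎

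### 4.2. Optimality of the exponent

The queries of our method lie in a ball whose radius does not depend on $n$. The following bound therefore applies to it. The proof is the usual random chain argument, as in [19].

**Theorem 4.2.** Let $L_P=R=1$, $x^0=0$, $\rho>0$ and $k=\lfloor1/(4\varepsilon)\rfloor\ge1$, and let $n$ be large enough. Consider a randomized method that makes fewer than $k$ calls, with all queries and its output of norm at most $\rho$. On some problem satisfying Assumption A.1, its error exceeds $\varepsilon$ with probability at least $9/10$.

*Proof.* Take uniformly random orthonormal vectors $v_1,\dots,v_k$. Put $s_0=k^{-1/2}$, $s_j=v_j^\top x$, $\theta=k^{-3/2}/4$ and
$$P(x)=\frac1{2\sqrt k}\sum_{j=1}^k\big(|s_j-s_{j-1}|-\theta\big)_+.$$
This ridge sum is $1$-Lipschitz and vanishes at the unit vector $k^{-1/2}\sum_jv_j$.

Answer the $t$-th query $x_t$ using only the first $t$ terms, and regard the output as $x_k$. Then $x_t$ depends only on the seed and $v_1,\dots,v_{t-1}$. Hence $\mathbb E(v_j^\top x_t)^2\le\rho^2/(n-k)$ for $j\ge t$.

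For large $n$, with probability $9/10$ all these inner products are below $\theta/2$ in absolute value. On this event the answers agree with those for $P$, and
$$P(x_k)\ge\frac{s_0-\theta/2-k\theta}{2\sqrt k}\ge\frac5{16k}>\varepsilon.$$
Averaging over the vectors gives a fixed instance. ∎

## 5. A comparison between our results and existing methods

The table lists dimension-free bounds for ridge sums of the form (1).

| Method | Access required | Calls |
|---|---|---|
| Subgradient method [13] | values and subgradients of $P$ | $O(\varepsilon^{-2})$ |
| Smoothing and primal-dual methods [4, 14, 18] | $A$, $A^\top$ and proximal maps | $O(\varepsilon^{-1})$ |
| Theorem 3.4 | values and subgradients of $P$ | $O(\varepsilon^{-1-\gamma})$ |

To our knowledge, no dimension-free bound below $\varepsilon^{-2}$ has been published for this class in the black-box model. A structural assumption is necessary, since the hard function of [13] has the form (1) with $g=\max$.

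*Structured oracles.* For general $f$ and $g$, the rate $1/\varepsilon$ is optimal even with matrix-vector products and proximal maps [16]. Faster rates hold for matrix games [10], and for sums with a separate oracle for each term [6]. These results use more than the oracle for $P$.

*Black-box methods.* Randomized smoothing [7] reduces the number of sequential rounds, but its total number of subgradients remains of order $\varepsilon^{-2}$. Bundle-level methods for unknown piecewise smooth functions [12, 21] depend on the number of pieces, which can be exponential for a ridge sum.

*Support vector machines.* Zhang, Saha and Vishwanathan [20] proved that the $O(1/\varepsilon)$ bound for cutting plane methods is tight for the regularized hinge loss. They obtained $O(1/\sqrt\varepsilon)$ by using its structure. Their preprint [17] anticipated extending its lower bound to all subgradient-based solvers. Corollary 4.1 rules out such an extension for the hinge loss when randomization is allowed.

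*Borrowed ideas.* The outer loop follows linear coupling [2] and acceleration with line search [15]. Correcting a cheap sample by an occasional accurate gradient is the idea of variance reduction [9]. The magnified distances are related to contracting proximal methods [5] and to iterative refinement [1]. Pushing a point until the function is touched from above by a paraboloid is suggested by Lasry–Lions regularization [11].

*Open questions.* We do not know whether deterministic methods can attain the exponent $1$, or whether the factor $\varepsilon^{-\gamma}$ can be replaced by logarithms. Our theorem also does not cover an arbitrary non-Lipschitz proximal term $f$.

## Appendix A. The proof of theoretical results

### A.1. Technical results

Let $H(a,d):=a^2/(|a|+d)$. For fixed $d\ge0$, it is convex and increasing in $|a|$, and
$$(|a|-d)_+\le H(a,d),\qquad H(2a,d)\le4H(a,d).$$

We use the Burkholder–Davis–Gundy inequality [3] in the following form. Let $\Phi$ be convex and increasing on $[0,\infty)$, with $\Phi(0)=0$ and $\Phi(2a)\le4\Phi(a)$. Then every martingale with $Y_0=0$ satisfies
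$$\mathbb E\,\Phi\big(\max_j|Y_j|\big)\le C\,\mathbb E\,\Phi\Big(\big(\textstyle\sum_j(Y_{j+1}-Y_j)^2\big)^{1/2}\Big),$$
with an absolute constant $C$.

**Lemma A.1.** Assume (2) and $\rho\delta\ge T^{-C}$. If $\sum_k(2^l|a_k^\top\xi|-d_k)_+\le4^l\rho\|\xi\|^2+\delta$ for all $l\ge0$, then
$$\sum_kH(a_k^\top\xi,d_k)\le C\Lambda(\rho\|\xi\|^2+\delta).$$

*Proof.* Taking the first $l$ with $2^l|a|\ge2d$ shows that $H(a,d)\le16\sum_{l\ge0}4^{-l}(2^l|a|-d)_+$. After summing over $k$, the $l$-th term of this series is at most $\rho\|\xi\|^2+\delta$. By (2), it is also at most
$$2^{1-l}\|\xi\|\le2^{-l}(\rho\delta)^{-1/2}(\rho\|\xi\|^2+\delta).$$
Use the first bound for $l\le C\Lambda$ and the second for larger $l$. ∎

### A.2. The proof of Lemma 2.1

A kink with value $u$ and width $w$ contributes $w\Psi(u/w)$ to $F$, where
$$\Psi(u)=|u|+\big(e^{-|u|}-e^{-\Lambda}\big)_+.$$
On $(-\Lambda,\Lambda)$ we have $\Psi''=e^{-|u|}$, and $\Psi'$ jumps by $e^{-\Lambda}$ at $\pm\Lambda$. For $\hat F$ and $G$, the function $\Psi$ is replaced by its piecewise linear interpolants $\Psi_f$ and $\Psi_c$ on the two grids.

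(a) Convexity gives $|u|\le\Psi\le\Psi_f\le\Psi_c$, and Jensen's inequality handles the shifts. On a cell $[a,a+\kappa]\subset[0,\Lambda]$ with $\kappa=b^{-2}$,
$$\Psi_c(u)-\Psi(u)\le\tfrac\kappa2e^{-a}(a+\kappa-u)\le\Psi(u)-|u|.$$
Since $h\ge0$, this gives $G\le2F$.

(b) If $|u_k(x')|\le(\Lambda+1)w_k$, then $|u_k(x')|\le|u_k(p)|/2$. Hence $w_k\le2\eta|a_k^\top(p-x')|$. By (2), the widths of these kinks sum to at most $4\eta\|p-x'\|$, which proves the second bound. The first follows from $\alpha(u)\le\Psi(u)-|u|+e^{-\Lambda}$, applied to the same kinks.

(c) The law of $t$ has density at most $1/2$ and atoms of total mass $e^{-\Lambda}$. Therefore
$$\mathbb E\big(|a|-|u+tv|\big)_+\le2H(a,|v|)+e^{-\Lambda}|a|.$$
Apply Lemma A.1, and note that $2e^{-\Lambda}\|\xi\|\le\rho\|\xi\|^2+\delta$. Moving $\chi$ by $\pm\xi$ changes each sampled kink by $\pm t\,a_k^\top\xi$. Its expected effect is thus at most $Q_F(x;\Lambda\xi)$, and the first part applies to $\Lambda\xi$. ∎

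### A.3. The proof of Lemma 2.2

It suffices to treat one kink of unit width, with value $u$ at $y$ and $u+s$ at $x$. Put $\kappa=b^{-2}$ and $\alpha=\alpha(u)$. Let $d(s)$ and $d_c(s)$ be the Bregman distances of $\Psi$ and $\Psi_c$ from $u$ to $u+s$. We must bound
$$E:=\Psi(u+s)-\Psi(u)-\Psi_f'(u)s.$$
If $|u|>\Lambda$, the three functions have the same value and slope at $u$, so $E\le d_c(s)$.

Now let $|u|<\Lambda$. We have
$$\Psi_c(u)-\Psi(u)\le C\kappa^2\alpha,\qquad|\Psi_c'(u)-\Psi'(u)|\le C\kappa\alpha,\qquad|\Psi_f'(u)-\Psi'(u)|\le C\alpha/\bar M.$$
Since $\Psi\le\Psi_c$, it follows that $d(s)\le d_c(s)+C\alpha(\kappa^2+\kappa|s|)$. For $|s|\le1$ we also have $d(s)\le d_c(s)+C\alpha s^2$, because the jumps of $\Psi_c'$ at $\pm\Lambda$ are at least those of $\Psi'$. Combining these bounds gives
$$E\le d_c(s)+C\alpha|s|\min\{|s|,\kappa\}+C\alpha/\bar M^2.$$

The slope of $\Psi_c$ changes by at least $\alpha/C$ within distance $1/2$ of $u$, in either direction. If that interval reaches $\pm\Lambda$, the jump supplies this change. Hence $d_c(s)\ge\alpha|s|/C$ whenever $|s|\ge1$.

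If $|s|<1/\bar M$, the middle term in the bound on $E$ is absorbed by the last one. Otherwise, let $M\le\bar M$ be the smallest power of two with $M\ge1$ and $M|s|\ge1$. Then
$$C\alpha|s|\min\{|s|,\kappa\}\le C\min\{1/M,\kappa\}\,\frac{d_c(Ms)}M\le\frac{\lambda_M}2\,\frac{d_c(Ms)}M.$$

Summing over the kinks gives the claim with $D_G^1+\frac12\sum_M\lambda_MD_G^M$ in place of $(1-\frac1{4b})\mathcal M$. Since $\lambda_1=1/b$, the former is at most the latter. ∎

### A.4. Reports and runs

**Lemma A.2.** A report by the child of level $i$ yields a vector violating level $i$.

*Proof.* Let $L^c$ be the child's stiffness, and let $\xi$ be $b$ times the reported vector. Then
$$h_i(x_i+\xi)>b^{-21}\nu_i+\frac{L^c}{2b}\|\xi\|^2.$$
Write $D(\xi)=D^1_{G_i}(x_i+\xi,x_i)$. We have $Q_{G_i}(x_i;\xi)\ge D(\xi)/2$, and $D(\lambda\xi)\ge\lambda D(\xi)$ for $\lambda\ge1$.

For $i<r$, put $\xi'=2b^3\xi$. Then $D(\xi')\ge b^{-22}\delta_i+\frac14Kb^{36}L\|\xi'\|^2$. Since $L_i\le Kb^{12}L$, the vector $b^{23}\xi'$ violates level $i$.

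For $i=r$, the value $h_r(x_r+\xi)$ is a sum of $O(\Lambda)$ terms, each at most $bM^{-2}D(M\xi)$ for a power of two $M\le\bar M$. So one of the vectors $\xi'=M\xi$ satisfies
$$D(\xi')\ge\frac{\delta_r}{Kb^{24}}+\frac{K^3L}{2b^3}\|\xi'\|^2.$$
Since $K\ge b^{100}$, the vector $Kb^{25}\xi'$ violates level $r$. ∎

**Lemma A.3.** Conditionally on the history at its start, a run has expected load at most $C\Lambda^2b$.

*Proof.* The *steps* of a run of level $i$ are its refreshes and accepted pushes. At most $C\Lambda$ refreshes occur in a row, because each doubles the odds. So a run has at most $M:=b^3$ steps. Refreshes and pushes occur only when no node overflows.

*One kink.* Fix a kink of $G_i$, including its weight, and let $y_j$ be its value at the anchor after $j$ steps. Then
$$y_{j+1}=y_j+\theta_j+\epsilon_j\pi_j.$$
Here $\theta_j$ comes from the changes of $x_i$ and $\chi_i$, and $\pi_j$ comes from the pushed vector, with $\pi_j=0$ for a refresh. Both are known before the fair sign $\epsilon_j$ is drawn. A final push that is accepted but not carried out is included formally. Put
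$$\gamma_j=(|\pi_j|-|y_j|)_+,\qquad f_j=2\big(-\operatorname{sgn}(y_j)\theta_j-|y_j|/M\big)_+,\qquad V=\Big(\sum_j\pi_j^2\Big)^{1/2}.$$
With $\beta=(1-1/M)^{-1}$, there is a predictable $\pi_j'$ with $|\pi_j'|\le|\pi_j|$ such that
$$|y_{j+1}|=\max\{|y_j+\theta_j|,|\pi_j|\}+\epsilon_j\pi_j'\ \ge\ \beta^{-1}(|y_j|+\gamma_j)-f_j+\epsilon_j\pi_j'.$$
Let $Y^*$ be the maximal function of the martingale $\sum_j\beta^{j+1}\epsilon_j\pi_j'$. Multiply the inequality by $\beta^{j+1}\le4$, and sum over the indices before the last $j$ with $\gamma_j>0$. At that last index, $|y_j|+\gamma_j=|\pi_j|\le V$. We obtain
$$\sum_j\gamma_j\le(4V+Y^*-|y_0|)_++4\sum_jf_j.$$
The Burkholder–Davis–Gundy inequality for $H(\cdot,|y_0|)$ now gives
$$\mathbb E\sum_j\gamma_j\le C\,\mathbb E\,H(V,|y_0|)+4\,\mathbb E\sum_jf_j.\tag{8}$$
We sum (8) over the kinks. Each pushed vector violates level $i$, so the left side is at least $\delta_i\,\mathbb E[\text{load}]$.

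*The terms $f_j$.* For a push, the $f_j$ sum to $D^M_{G_i}(x,x_i)$. This is at most $K\nu_i=\delta_i/b$ by (4), since the child does not overflow.

For a refresh, split $\theta_j$ into its two sources. The $f_j$ then sum to at most
$$D^{2M}_{G_i}(x,x_i)+M^{-1}Q_{G_i}\big(x_i;b^4(\chi-\chi_i)\big)\le\delta_i/b+2\delta_i/M,$$
by (4), (6) and the fact that the tree is settled. So the second term of (8) contributes at most $C\Lambda(\delta_i/b)(1+\mathbb E[\text{load}])$.

*The terms $H(V,|y_0|)$.* We may assume that the run has an accepted push. Then neither the node nor, for $i\ge2$, the child of level $i-1$ overflowed at the position $x^{\rm s}$ where the run started. Otherwise, settling would have ended the run before any push.

We claim that every vector $\xi=2^l\Xi$ formed at the last accepted push satisfies
$$\sum_{\rm kinks}\big(|a^\top\xi|-|y_0|\big)_+\le C\Lambda\big(L_{i-1}\|\xi\|^2+\delta_{i-1}\big).\tag{9}$$
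Vectors shorter than $\delta_{i-1}/2$ satisfy all the bounds used below by (2), and longer ones are probes.

Let $i\ge2$. Since $\zeta_i=0$ at the start, $y_0=y+\theta'+\theta''$. Here $y$ is a kink of $G_{i-1}$ at $x_{i-1}$, while $\theta'$ comes from $x^{\rm s}-x_{i-1}$ and $\theta''$ from $\chi^{\rm s}-\chi_{i-1}$. Use $|y_0|\ge|y|+\operatorname{sgn}(y)(\theta'+\theta'')$ and split $|y|$ into thirds. The left side of (9) is then at most
$$Q_{G_{i-1}}(x_{i-1};4\xi)+D^3_{G_{i-1}}(x^{\rm s},x_{i-1})+Q_{G_{i-1}}\big(x_{i-1};b^4(\chi^{\rm s}-\chi_{i-1})\big).$$
Step 1 of Push, (4) and (6) give (9).

Let $i=1$, and use the smoothed functions at the start of the run. The left side of (9) is
$$Q_G(x^{\rm s};\xi)\le2F(x^{\rm s})+2Q_F(x^{\rm s};\xi).$$
Here $F(x^{\rm s})+L\|\chi^{\rm s}\|^2\le\nu$. Step 1 of Push, (5) and $\Pi(\chi^{\rm s})\ge-\nu/2$ show that $q(\xi')\le L\|\xi'\|^2+\nu$ for every $\xi'=2^l\xi$. Lemma 2.1(c) gives (9).

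For 4-wise independent signs, the second and fourth moments give $\operatorname{avg}_\Xi|a^\top\Xi|\ge V/\sqrt3$. Also $\operatorname{avg}_\Xi\|\Xi\|^2=\sum_j\|\xi_j\|^2$. By Jensen's inequality, (9) and Lemma A.1,
$$\sum_{\rm kinks}H(V,|y_0|)\le C\Lambda^2\Big(L_{i-1}\sum_j\|\xi_j\|^2+\delta_{i-1}\Big)\le\frac C\Lambda\,\delta_i\cdot\text{load}+C\Lambda^2b\,\delta_i.$$
The load is bounded, and its coefficient on the right of (8) is at most $\delta_i/2$ for large $b$. This proves the lemma. ∎

### A.5. The proof of Lemma 3.1

Write $X=W+\mathcal E^{\rm start}-\mathcal E^{\rm end}$. A non-root node starts with energy $0$. For a leaf, $X=G(x)-F(x)\ge0$ at the final position, so the claim holds. For other nodes we argue by induction on the height.

*Moves of $\chi$.* Each move $\pm\xi'$ has $q(\xi')>L\|\xi'\|^2$. By (5), it raises $\Pi$ in expectation by at least $q(\xi')/2$. Since $\Pi$ starts nonnegative and never exceeds $\nu'$,
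$$\mathbb E\sum q(\xi')\le2\nu',\qquad\mathbb E\sum\|\xi'\|^2\le2\nu'/L.\tag{10}$$

*The number of anchors.* Let $I_i$ count the anchors of level $i$, with $I_0=1$. Let $J_i$ count the calls of Reset$(i)$ caused by overflow of its child, and $J_i'$ those made directly by Test.

Each reset counted by $J_i'$ ends an interval in which the martingale $\chi$ moved by more than $(\delta_i/(b^8L_i))^{1/2}$. These intervals are disjoint and are bounded by stopping times. Hence (10) gives
$$\sum_i\delta_i\,\mathbb EJ_i'\le Kb^{20}\nu'=K\nu/b^2.\tag{11}$$

By Lemma A.3, a run ends through excess load with probability at most $C\Lambda^2/b\le1/2$. So the expected number of runs of level $i$ is at most $2\,\mathbb E(I_{i-1}+J_i+J_i')$. Each run has at most $C\Lambda^3b$ anchors in expectation. Iterating over the $r$ levels gives
$$\sum_i\delta_i\,\mathbb EI_i\le b^2Z,\qquad Z:=\nu+\sum_i\delta_i\,\mathbb E(J_i+J_i').\tag{12}$$

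*Jumps of the energy.* Resets and refreshes do not raise $\mathcal E$, by Lemma 2.1(a).

A completed push at level $i$ has passed its test. By Lemma 2.1(a,c), it raises $\mathcal E$ by at most $C\Lambda Ls_i^2\le\delta_i/(Kb^7)$.

For a move of $\chi$, apply Lemma 2.1(c) with $\rho=q(\xi')/\|\xi'\|^2$ and $\delta=q(\xi')$. This is allowed because $\xi'$ maximizes the ratio. The expected rise of $\mathcal E$ is at most $C\Lambda^3q(\xi')$.

By (10) and (12), the total jump $\mathcal J$ of the energy satisfies $\mathbb E\mathcal J\le Z/(Kb^5)+C\Lambda^3\nu'$.

*Moves of $x$.* The function $F$ is fixed during the life of each child of level $r$. If $x$ moves during that life, the node did not overflow at $x_r$, so $B(x_r)\le2\nu$.

Apply Lemma 2.2 between the creation and the end of each such child $c$. At the end, $h_r(x)\le\mathcal E_c^{\rm end}$. Every child has $W_c=X_c+\mathcal E_c^{\rm end}$. Summing gives
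$$X\ge\sum_cX_c+\frac1{4b}\sum_c\mathcal E_c^{\rm end}-\mathcal J-\frac{C\nu I_r}{\bar M^2},$$
where $c$ ranges over all children of all levels.

The overflows give
$$\frac1{4b}\sum_c\mathcal E_c^{\rm end}\ge\frac1{8Kb^2}\sum_i\delta_iJ_i.$$
The induction hypothesis and (12) give
$$\mathbb E\sum_cX_c\ge\mu\,\mathbb E(\mathcal N-1)-\frac Z{Kb^4}.$$
Finally, $C\nu\,\mathbb EI_r/\bar M^2\le Cb^2Z/K^2$. Altogether,
$$\mathbb EX\ge\mu\,\mathbb E(\mathcal N-1)+\frac1{8Kb^2}\sum_i\delta_i\,\mathbb EJ_i-\frac{2Z}{Kb^4}-C\Lambda^3\nu'.$$
The second term absorbs the part of $Z$ containing the $J_i$. By (11), the remaining loss is at most $b^{-5}\nu/2$. Since $b^{-5}\nu/2\ge\mu$, the claim follows. ∎

### A.6. The proof of Lemma 3.2

We first define the multipliers. For a kink $u_k$ of a node, write $u_{k,s}$ for its sampled versions in (3). Let $\mathbb E_s$ average over the samples of the function in question.

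A leaf has $\hat\sigma_k=\mathbb E_s\operatorname{sgn}u_{k,s}(y)$ at the position $y$. For another node, write $h_i=\sum_Mc_{i,M}D^M_{G_i}(\cdot,x_i)$. The kinks of $h_i$ are indexed by $(k,s,M)$. Define
$$\hat\sigma_k=\mathbb E_s\operatorname{sgn}u_{k,s}(x_r)+\sum_{i,M}c_{i,M}\,\mathbb E_s\big[\hat\sigma_{k,s,M}-\operatorname{sgn}u_{k,s}(x_i)\big].\tag{13}$$
The first average uses the samples of $\hat F$, and the $i$-th bracket uses those of $G_i$. By induction, $\nabla U(y)=\nabla\ell+\sum_k\hat\sigma_ka_k$ and $|\hat\sigma_k|\le C$.

Every kink in the tree has the form $c\,(u+\text{const})$, where $c>0$ and $u$ is a kink of $P$. Give it the *price* $c|u(x^\star)|$ and the *target* $\operatorname{sgn}u(x^\star)$. The *slack* of a multiplier vector $\sigma$ is
$$\sum\text{price}\cdot(1-\sigma\cdot\text{target}).$$
Let $S_\phi(x)\ge0$ be the slack of the signs of the kinks of $\phi$ at $x$. Let $\hat S$ be the slack of a node's multipliers. At the root, $\hat S=-\hat\ell_t(x^\star)$.

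We use three facts.

1. Every $S_\phi(x)$ that occurs is at most $T^C$. Indeed, a kink of $P$ with the wrong sign at a query $x'$ has $|u(x^\star)|\le|a^\top(x^\star-x')|$.
2. Averaging over symmetric shifts of the kinks retains at least half of $S_\phi(x)$.
3. We have $S_{\hat F}\ge(1-Cb^{-2})S_G$. Indeed, the tail probability of a rounded law at a point off its grid is the average of the unrounded tail over the cell. Within a coarse cell of $(-\Lambda,\Lambda)$, that tail varies by a factor of at most $e^{b^{-2}}$. Outside this interval the tails agree.

From (13) and fact 3,
$$\hat S\ge\sum_i\hat S_i-\frac{C\Lambda}b\sum_iS_{G_i}(x_i),\tag{14}$$
where $\hat S_i$ belongs to the child of level $i$.

Fix a place in the tree and a level $i$, and sum over all cuts, using the node that occupies this place at each time. At each visit to step 4, the probability of a cut is $\omega_i$ times the probability of refreshing this level, provided $\omega_i<T$. Hence an anchor with odds $\omega$ is present for at most $\omega$ cuts in expectation. This also holds when $\omega\ge T$.

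Anchors not created by a refresh of their own level have odds $e^{-\Lambda}$. By fact 1, they contribute negligibly to $\mathbb E\sum_tS_{G_i}(x_i)$.

A refresh at $y$ creates an anchor with odds $2\omega_i$. Its slack is at most $2S_G(y)$, by fact 2 and because it uses the current $\chi$. The probability of this refresh is $1/\omega_i$ times that of a cut at $y$. Therefore
$$\mathbb E\sum_tS_{G_i}(x_i)\le4\,\mathbb E\sum_tS_G(y_t)+\mathrm{negl}.\tag{15}$$

We now show that a place of height $j$ satisfies
$$\mathbb E\sum_t\hat S\ge4^{-j-1}\,\mathbb E\sum_tS_h(y_t)-\mathrm{negl}.$$
For leaves this is fact 2. For other nodes, apply the induction hypothesis to all children in (14), and note that $S_{h_r}\ge S_G$. With (15), this gives
$$\mathbb E\sum_t\hat S\ge\Big(4^{-j}-\frac{C\Lambda}b\Big)\,\mathbb E\sum_tS_G(y_t)-\mathrm{negl}.$$
Since $j\le m^2+1$, $b$ is large and $S_G\ge S_h/2$, the induction closes. At the root it proves the lemma. ∎

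### A.7. The proof of Lemma 3.3

The expected number of cuts at which some level has odds $e^{-\Lambda}$ is negligible. Their errors are at most $T^C$, because every cut is a bounded combination of linearizations of $P-P^\star$ at queries, with coefficients summing to $1$.

Consider any other cut, at a position $y$. Every anchor was then set by a refresh, when no node overflowed.

For a node, put $\rho=\sqrt{\nu/L}$, $\Gamma=b^2(\nu+\rho)$ and $\hat\ell=\ell+\sum_k\hat\sigma_ku_k$. We show by induction that each non-root node satisfies
$$\sum_k|\hat\sigma_k-\operatorname{sgn}u_k(o)|\,|u_k(o)|\le\Gamma,\qquad\hat\ell(y)\ge h(y)-\Gamma.\tag{16}$$

We have $\|\chi_i\|\le\rho$ and $\|\zeta_i\|\le\rho$. By Lemma 2.1(b), the quantity $B$ for level $i$ at $x_i$ is at most $C\nu$, and at the root it is at most $C\rho$. Let $\bar B$ be the applicable bound, and put $E=\bar B+b^{-30}(\nu+\rho)$.

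Let $M_i$ be the largest magnification in $h_i$, and let $\Gamma_i$ belong to the child of level $i$. The choice of parameters gives $M_i\Gamma_i\le b^{-30}(\nu+\rho)$.

On either grid, $\mathbb P(|u+tw|\le w)\le C\alpha(u/w)$. So any weights $0\le\theta_{k,s}\le C$ satisfy
$$\sum_k\mathbb E_s\,\theta_{k,s}w_k\le\sum_k\mathbb E_s\,\theta_{k,s}|u_{k,s}(x_i)|+C\bar B,\tag{17}$$
where the widths are those of level $i$.

Take $\theta_{k,s}=\sum_Mc_{i,M}|\hat\sigma_{k,s,M}-\operatorname{sgn}u_{k,s}(x_i)|$. The child's kink $(k,s,M)$ has the value $u_{k,s}(x_i)/M$ at $x_i$. Hence the child's first inequality in (16), together with (17), gives
$$\sum_k\mathbb E_s\,\theta_{k,s}\big(|u_{k,s}(x_i)|+w_k\big)\le CE.\tag{18}$$

*The first inequality.* For a non-root node, $|u_k(o)|\le b(w_k+|a_k^\top\chi_i|)$. By (18) and (2), the brackets in (13) contribute at most $Cb(E+\rho)$.

For the first term of (13), take $\theta_{k,s}=|\operatorname{sgn}u_{k,s}(x_r)-\operatorname{sgn}u_k(o)|$. Since $h(o)=0$ and $\nabla h(o)=0$,
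$$\sum_k\mathbb E_s\,\theta_{k,s}|u_{k,s}(x_r)|=\hat F(x_r)\le\nu.$$
By (17), this term contributes at most $Cb(\nu+\rho)$. The total is below $\Gamma$.

*The second inequality.* Let $\ell_0$ be the cut formed with the first term of (13) alone. Its gradient is $\nabla\hat F(x_r)$, and
$$\ell_0(x_r)=\hat F(x_r)-\sum_k\mathbb E_s\big[\operatorname{sgn}(u_{k,s})\,(u_{k,s}-u_k)\big](x_r)\ge F(x_r)-C(\Lambda\bar B+\rho).$$
Here we used $\mathbb E[\operatorname{sgn}(u+tv)\,tv]\le C\Lambda|v|\,\alpha(u/|v|)$ for the variable $t$, and (2) for the shifts. Lemma 2.2 and $h_r(y)\le\nu_r$ then give
$$\ell_0(y)\ge h(y)-C(\Lambda E+\rho).$$

Now consider the contribution of the $i$-th bracket to $\hat\ell$. At $x_i$, its absolute value is at most $C(\Lambda E+\rho)$. This follows from (18), (2) and
$$|u_k(x_i)|\le|u_{k,s}(x_i)|+\Lambda w_k+\sum_j|a_k^\top\zeta_j|.$$
Its change from $x_i$ to $y$ equals the change of the child's cut. By (16) for the child, that change is at least $-2\Gamma_i$. Hence
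$$\hat\ell(y)\ge h(y)-C(\Lambda E+\rho).\tag{19}$$
This proves (16) for an inner node. For a leaf, the same estimates apply with $x_r=y$, the coarse grid and no children.

The derivation of (19) also applies to the root. There $\rho=b^{-15}\nu$ and $E\le C\rho$, so the error is at most $C\Lambda b^{-14}\Delta\le\Delta/b$. ∎
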